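\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[mathscr]{eucal}
\usepackage{hyperref}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ind}{Ind}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}

\newcommand{\esp}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Complex}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\sym}[1]{{\mathscr{S}_{#1}}}
\newcommand{\centr}[1]{{\mathscr{B}_{#1}}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\begin{document}

\title[Diameters of compact Lie groups]{Diameters of compact simple Lie groups and averages in the stable range}
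\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $A^k=G$ whenever $k\ge C\mu(A)^{-1/d}$. Here $G$ is a compact connected simple Lie group with Haar measure $\mu$, $A$ is any set of positive measure, $d$ is the least codimension of a proper closed subgroup and $C$ is an absolute constant. This settles the diameter conjecture of Ellis, Kindler, Lifshitz and Minzer~\cite{EKLM}, and is optimal up to the value of $C$. We also obtain an inverse theorem in an arbitrary compact Lie group: if $\mu(A^2)\le K\mu(A)$, then $A^2$ has density at least $K^{-4}$ in a coset of a closed subgroup of codimension $O(\log^2K)$. In the classical groups, density in a coset is turned into a full coset by means of Haar averages of degree proportional to the rank. Like Dehaye~\cite{De}, we control those averages by counting matchings.
\end{abstract}

\maketitle

\section{Introduction}

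Let $G$ be a compact connected group with Haar probability measure $\mu$. If $A\subset G$ has positive measure, the sets $A^k=\{a_1\cdots a_k : a_i\in A\}$ eventually fill $G$. The first $k$ for which this happens is called the \emph{diameter} of $G$ with respect to $A$. The problem of bounding it in terms of $\mu(A)$ has been approached from several directions:
\begin{itemize}
\item Kemperman~\cite{Ke} proved that $\mu(AB)\ge\min(1,\mu(A)+\mu(B))$ for nonempty compact sets. This gives diameter $O(1/\mu(A))$, which is the right answer for a torus.

\item Gowers~\cite{Go} showed that products grow much faster when $G$ has no nontrivial representation of small dimension. In $\SU(n)$, his method gives $A^3=G$ when $\mu(A)>n^{-1/3}$. Using hypercontractivity, Ellis, Kindler, Lifshitz and Minzer~\cite{EKLM} lowered this threshold to $\exp(-cn^{1/3})$. They also obtained diameter $O_\delta(1)$ when $\mu(A)\ge\exp(-cn^{1-\delta})$.

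\item In a fixed group, Breuillard and Green conjectured that the small sets with the least doubling are neighborhoods of large subgroups. The corresponding doubling bound was proved by Jing, Tran and Zhang~\cite{JTZ} for $\SO(3)$ and by Machado~\cite{Ma} in general. It determines how the diameter behaves as $\mu(A)\to0$, up to an unspecified constant that depends on $G$.
\end{itemize}

Ellis, Kindler, Lifshitz and Minzer~\cite[Section 1.3]{EKLM} conjectured a bound that is sharp in the measure and uniform in the rank. Our first aim is to prove it.

\begin{thm}
\label{diameter}
There is an absolute constant $C$ with the following property. Let $G$ be a compact connected simple Lie group, and let $d$ be the least codimension of a proper closed subgroup of $G$. If $A\subset G$ is measurable and $\mu(A)>0$, then
$$
A^k=G\qquad\text{for every integer } k\ge C\mu(A)^{-1/d}.
$$
\end{thm}
The set $A$ is not required to be symmetric or to contain the identity.

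Set $\beta=1$ for $\SO(n)$ and $\Spin(n)$, $\beta=2$ for $\SU(n)$ and $\beta=4$ for $\Sp(2n)$. When $n\ge5$ we have $d=\beta(n-1)$, the dimension of the projective space on which $G$ acts. The elements that move a given point of that space by an angle at most $\theta<\pi/2$ form a set $A$ with $\mu(A)\ge(c\theta)^d$ for an absolute $c>0$ (see Lemma~\ref{sphere}). Since $A^k\ne G$ as long as $k\theta<\pi/2$, only the value of $C$ can be improved.

The conjecture is phrased in \cite{EKLM} with $\beta n$ in place of $\beta(n-1)$. The two bounds agree up to a factor $e^2$ when $\mu(A)\ge e^{-n^2}$. The example above shows that $\beta(n-1)$ has to be used if arbitrarily small sets are allowed.

Our second aim is to describe the sets whose powers grow slowly. Theorem~\ref{inverse}, stated in Section~\ref{secinverse}, applies to every compact Lie group. A special case is that a compact set with $0<\mu(A^2)\le K\mu(A)$, where $K\ge2$, is related to a closed subgroup $H$ with
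$$
\codim H\le 800\log^2K,
$$
in the sense that $A^2$ has density at least $K^{-4}$ in a coset of $H$. Neither bound involves the dimension of $G$. Qualitative structure theorems for sets of small doubling in locally compact groups are due to Carolino~\cite{Ca}, who built on the work of Breuillard, Green and Tao~\cite{BGT}. Our bounds are closer in shape to those of Sanders~\cite{Sa} for abelian groups.

To pass from Theorem~\ref{inverse} to Theorem~\ref{diameter}, we need an entire coset inside a bounded power of the set. For this we use a computation that resembles Dehaye's proof~\cite{De} of the trace formulas of Diaconis and Shahshahani~\cite{DS}. In the stable range, an average over a classical group can be moved to a symmetric group, where it becomes a sum over matchings. This works in the same way for all the Cartan types, and for integrands of degree proportional to $n$. Dehaye's integrands are class functions. Ours are powers of matrix coefficients of the adjoint representation, so we make the transfer in the form provided by the Weingarten calculus \cite{CS,CM,Mat}. The length of the stable range is what allows us to work with densities as small as $e^{-cn}$.

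Some other ideas should be credited. The proof of Proposition~\ref{three} uses the heat flow approach to convolution inequalities of Carlen, Lieb and Loss~\cite{CLL} and Bennett and Bez~\cite{BB}. The subgroup in Theorem~\ref{inverse} is the stabilizer of an extremal function. Subgroups were extracted from near equality in Young's inequality by Fournier~\cite{Fo}, and from a variational problem by Gowers, Green, Manners and Tao~\cite{GGMT}. We estimate its codimension by moment bounds in the style of Bonami~\cite{Bo} and a duality argument like the one behind Chang's lemma~\cite{Ch}. Finally, Keevash and Lifshitz~\cite{KL} bounded diameters of alternating groups by first finding a pointwise stabilizer in a small power of the set, and we follow the same plan.

Section~\ref{rep} fixes notation and collects what we need about invariants, subgroups and double cosets of the classical groups. Section~\ref{proofs} contains the proofs of the main results, followed by a few remarks.

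\section{Invariants and subgroups of the classical groups}
\label{rep}
We use the book of Goodman and Wallach~\cite{GW} as a general reference for representation theory.

\subsection{Notation}

\subsubsection*{Classical groups.} Let $\F$ be $\mathbb{R}$, $\Complex$ or $\mathbb{H}$, and let $\beta=\dim_{\mathbb{R}}\F$. We write $G_n$ for the corresponding group $\SO(n)$, $\SU(n)$ or $\Sp(2n)$ of isometries of $\F^n$. Subspaces of $\F^n$ and their dimensions are taken over $\F$. The group $G_n$ is transitive on orthonormal $j$-frames when $j<n$. The \emph{pointwise} stabilizer of a subspace $E$ is denoted $G_E$. It is isomorphic to $G_{n-\dim E}$, and
$$
G_E\cap G_F=G_{E+F},\qquad xG_Ex^{-1}=G_{xE}.
$$
The standard complex representation $V$ is $\Complex^n$ in the first two cases and $\Complex^{2n}$ in the third. The Lie algebra $\g\subset\End(V)$ carries the invariant inner product $\langle\xi,\zeta\rangle=\tr(\xi\zeta^*)$.

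\subsubsection*{Measures and densities.} All Haar measures have mass $1$, and $\esp_Gf$ is the Haar average of $f$. If $H$ is a closed subgroup of $G$, the \emph{density} of a set $W$ in the coset $Hx$ is $\mu_H(H\cap Wx^{-1})$. Left cosets are covered by $xH=(xHx^{-1})x$. If $K\subset H$ is a closed subgroup, the density in $Hx$ is the average of the densities in the cosets $Ky\subset Hx$, and similarly on the other side.

\subsubsection*{Derivatives.} For a smooth real function $F$ on $G_n$, the gradients $\nabla^LF(x)$ and $\nabla^RF(x)$ are the elements of $\g$ given by
$$
\langle\nabla^LF(x),\xi\rangle=\tfrac{\mathrm{d}}{\mathrm{d}t}\big|_{0}F(e^{t\xi}x),\qquad
\langle\nabla^RF(x),\xi\rangle=\tfrac{\mathrm{d}}{\mathrm{d}t}\big|_{0}F(xe^{t\xi}).
$$
They satisfy $\nabla^LF(x)=\Ad_x\nabla^RF(x)$, and $|\nabla F|$ is their common length. Convolution is $F_1*F_2(x)=\int F_1(y)F_2(y^{-1}x)\ud y$. The Laplacian $\Delta$ is bi-invariant, so $\Delta(F_1*F_2)=\Delta F_1*F_2=F_1*\Delta F_2$.

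\subsubsection*{Constants and norms.} The letter $C$ denotes an absolute constant, which may change from one occurrence to the next. For a matrix, $\|\cdot\|$ is the operator norm.

\subsection{Matchings}
A tensor in $\End(V)^{\otimes k}$ has $2k$ indices. In the orthogonal and symplectic cases, each matching $M$ of those indices gives an invariant tensor $\delta_M$, obtained by placing the invariant bilinear form on every pair. It is defined up to a sign, which will not matter. For $\SU(n)$ we keep only the matchings that pair row indices with column indices, and use the identity matrix. There are at most $(2k-1)(2k-3)\cdots1$ tensors in each case.

\begin{thm}[First fundamental theorem and Gram matrices]
\label{gram}
If $2k<n$, the tensors $\delta_M$ span the invariants of $G_n$ in $\End(V)^{\otimes k}$. The eigenvalues of their Gram matrix are indexed by the partitions $\lambda\vdash k$, and are equal to
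$$
\prod_{(i,j)\in\lambda}(n+2j-i-1),\qquad\prod_{(i,j)\in\lambda}(n+j-i),\qquad\prod_{(i,j)\in\lambda}(2n-2i+j+1)
$$
for $\SO(n)$, $\SU(n)$ and $\Sp(2n)$ respectively.
\end{thm}

The first statement is classical~\cite{GW}; the condition $2k<n$ excludes the determinant from the invariants of $\SO(n)$. The three eigenvalue formulas can be found together in \cite[Section 2]{Mat}.

\subsubsection*{Remark.} The orthogonal and symplectic formulas rest on the decomposition
$$
\ind_{\centr{2k}}^{\sym{2k}}1=\sum_{\lambda\vdash k}\chi_{2\lambda}
$$
of the action of the symmetric group on matchings, and on its twist by the sign character. Here $\centr{2k}$ is the stabilizer of one matching. The same two decompositions drive the computations of \cite{De}.

\subsection{Subgroups of small codimension}
The next lemma is a weak form of a result of Hsiang and Hsiang~\cite{HH}. We include a proof, which uses two standard facts about a classical simple Lie algebra of large rank $r$. Call the standard representation and its dual \emph{natural}. First, an irreducible complex representation of dimension less than $r^2/2$ is trivial or natural. Second, a tensor product of two natural representations has no natural constituent.

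\begin{lemma}
\label{subgroups}
For $n$ large enough, every closed subgroup $H\subset G_n$ of codimension at most $n^2/300$ contains a subgroup $G_E$ with $\dim E\le n/12$.
\end{lemma}
\begin{proof}
The Lie algebra $\h$ of $H$ has dimension at least $n^2/3$ and rank at most $n$. It is the sum of its center and of simple ideals, and a simple Lie algebra of rank $r$ has dimension at most $4r^2$. Some simple ideal $\s$ thus has rank $r\ge n/12$. For large $n$ it is classical.

Both $V$ and $\g/\h$ have dimension less than $r^2/2$, and $\s$ acts trivially on $\h/\s$. All the constituents of the $\s$-modules $V$ and $(\g/\s)\otimes\Complex$ are therefore trivial or natural.

Let $E\subset\F^n$ be the subspace annihilated by $\s$, let $j=\dim E$, and let $\g_E\supset\s$ be the Lie algebra of $G_E$. Comparing ranks gives $n-j\ge r$, so $\g_E$ is simple. The part $V'$ of $V$ that corresponds to $E^\perp$ is a sum of natural representations. Hence $\g_E\otimes\Complex\subset V'\otimes V'^*$ has no natural constituent, and $\s$ must act trivially on $\g_E/\s$. This makes $\s$ an ideal of $\g_E$, so $\s=\g_E$ and $G_E\subset H$.

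Since $\h$ normalizes $\s$, it preserves $E$. Its codimension is then at least $j(n-j)\ge jn/12$, which gives $j\le n/25$.
\end{proof}

\subsection{Double cosets}
\label{secdouble}
Let $E$ have dimension $j\le n/4$, and let $H=G_E$. We write elements of $G_n$ in blocks for the decomposition $E\oplus E^\perp$:
$$
g=\begin{pmatrix}X(g)&Z(g)\\Y(g)&*\end{pmatrix},\qquad Y^*Y=I-X^*X,\qquad ZZ^*=I-XX^*.
$$
In this range the multiplication of double cosets does not depend on $n$. Such rules are familiar from the theory of infinite-dimensional groups (see Neretin~\cite{Ne}).

\begin{lemma}
\label{double}
\begin{enumerate}
\item If $X(g)=X(g')$, then $HgH=Hg'H$.
\item Let $X_i=X(g_i)$. For each $j\times j$ matrix $\Gamma$ with $\|\Gamma\|\le1$, there is $h\in H$ such that
$$
X(g_1hg_2)=X_1X_2+(I-X_1X_1^*)^{1/2}\,\Gamma\,(I-X_2^*X_2)^{1/2}.
$$
\item If $l\ge1$ is an integer and $\|X(g)\|\le\cos(\pi/2l)$, then $(HgH)^{2l}=G_n$.
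\end{enumerate}
\end{lemma}
\begin{proof}
\begin{enumerate}
\item The columns of $Y(g)$ and those of $Y(g')$ have the same Gram matrix. Since $j<n-j$, there is $h\in H$ such that $hg$ and $g'$ agree on $E$. Then $g'^{-1}hg\in H$.

\item We have $X(g_1hg_2)=X_1X_2+Z(g_1)hY(g_2)$. Write
$$
Z(g_1)=(I-X_1X_1^*)^{1/2}P^*,\qquad Y(g_2)=Q(I-X_2^*X_2)^{1/2},
$$
where $P,Q:E\to E^\perp$ are isometries. Since $n-j>2j$, there is an isometry $P':E\to E^\perp$ with $P^*P'=0$, and there is $h\in H$ with $hQ=P\Gamma+P'(I-\Gamma^*\Gamma)^{1/2}$. Then $P^*hQ=\Gamma$.

\item Let $\theta=\pi/2l$ and $1\le i<l$. Suppose that $\|X_1\|\le\cos i\theta$ and $\|X_2\|\le\cos\theta$. The square roots in part (2) are at least $\sin i\theta$ and $\sin\theta$, so every matrix within distance $\sin i\theta\sin\theta$ of $X_1X_2$ occurs. One of those matrices is a multiple of $X_1X_2$ of norm at most
$$
\cos i\theta\cos\theta-\sin i\theta\sin\theta=\cos(i+1)\theta.
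$$
By induction, $(HgH)^l$ contains an element with $X=0$. By part (2), every matrix of norm at most $1$ is then the block of an element of $(HgH)^{2l}$. We conclude by part (1).\qedhere
\end{enumerate}
\end{proof}

\section{Proofs}
\label{proofs}
We begin with the average in the stable range.

\begin{prop}
\label{moments}
Let $\xi,\zeta\in\g$ be unit vectors and let $2k<n$. Then
$$
\left|\esp_{G_n}\langle\Ad_g\xi,\zeta\rangle^k\right|\le\frac{(2k-1)(2k-3)\cdots1}{(n-k)^k}.
$$
In particular, for $n\ge52$,
\begin{equation}
\label{tail}
\mu\{g:\langle\Ad_g\xi,\zeta\rangle>1/9\}\le e^{2-n/26}.
\end{equation}
\end{prop}
\begin{proof}
Let $\Pi$ be the orthogonal projection on the invariants in $\End(V)^{\otimes k}$. The average equals $\langle\Pi\xi^{\otimes k},\Pi\zeta^{\otimes k}\rangle$, so it is enough to bound $|\Pi\xi^{\otimes k}|^2$.

A matching $M$ joins the $k$ copies of $\xi$ into loops. In the orthogonal and symplectic cases, the adjoint of $\xi$ for the bilinear form is $-\xi$. In all cases we thus get
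$$
\langle\xi^{\otimes k},\delta_M\rangle=\pm\prod_i\tr(\xi^{l_i}),
$$
where the $l_i$ are the lengths of the loops. This has modulus at most $1$, because $\tr\xi=0$ and $|\tr\xi^l|\le|\xi|^l$ for $l\ge2$. Every eigenvalue in Theorem~\ref{gram} is at least $(n-k)^k$, so
$$
|\Pi\xi^{\otimes k}|^2\le(n-k)^{-k}\sum_M|\langle\xi^{\otimes k},\delta_M\rangle|^2\le(n-k)^{-k}\,\#\{\text{matchings}\}.
$$

The number of matchings is at most $k^k$. Take for $k$ the largest even integer not exceeding $n/26$. Markov's inequality bounds the measure in \eqref{tail} by $(9k/(n-k))^k\le(9/25)^k\le e^{-k}$.
\end{proof}

This estimate forces the gradient of a convolution to be small. The reason is that its left gradient can be computed from the first factor and its right gradient from the second, while the two are related by $\Ad$.

\begin{prop}
\label{three}
Let $n\ge1000$. If $A_1,A_2,A_3\subset G_n$ all have measure at least $e^{-n/400}$, then $A_1A_2A_3=G_n$.
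\end{prop}
\begin{proof}
Fix $g\in G_n$. Let $f_1,f_2,f_3$ be the solutions of $\partial_tf=\Delta f$ that start from the indicator functions of $A_1^{-1}g$, $A_2$ and $A_3$. For $t>0$ they are smooth, with values in $(0,1]$. Set $F_i=f_i^2$, so that
$$
\partial_tF_i=\Delta F_i-\frac{|\nabla F_i|^2}{2F_i}.
$$
Let $I(t)$ be the total mass of the measure
$$
\mathrm{d}\nu=F_1(yz)F_2(y)F_3(z)\ud y\ud z.
$$
As $t\to\infty$, $I(t)$ tends to $\prod_i\mu(A_i)^2$. As $t\to0$, it tends to the measure $I(0)$ of the set of pairs $(y,z)\in A_2\times A_3$ with $yz\in A_1^{-1}g$. We have to show that $I(0)>0$.

Let $\Phi=F_2*F_3$, and let $a_1,a_2,a_3$ be the values of $|\nabla F_i|/F_i$ at $yz$, $y$ and $z$ respectively. We have $I=\int F_1\Phi$. The Laplacian can be moved between the three functions, so
\begin{equation}
\label{derivative}
I'(t)=-3\int\langle\nabla^LF_1,\nabla^L\Phi\rangle-\frac12\int(a_1^2+a_2^2+a_3^2)\ud\nu.
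\end{equation}
Now
\begin{align*}
\nabla^L\Phi(x)&=\int\nabla^LF_2(y)\,F_3(y^{-1}x)\ud y,\\
\nabla^R\Phi(x)&=\int F_2(xz^{-1})\,\nabla^RF_3(z)\ud z.
\end{align*}
Since $|\nabla\Phi(x)|^2=\langle\nabla^L\Phi(x),\Ad_x\nabla^R\Phi(x)\rangle$, it follows that
$$
|\nabla\Phi(x)|^2=\iint\langle\nabla^LF_2(y),\Ad_x\nabla^RF_3(z)\rangle\,F_3(y^{-1}x)F_2(xz^{-1})\ud y\ud z.
$$
Let $\rho(x)\ge0$ be the contribution of the pairs $(y,z)$ for which the inner product exceeds $\frac19|\nabla F_2(y)||\nabla F_3(z)|$. With $\Phi_2=|\nabla F_2|*F_3$ and $\Phi_3=F_2*|\nabla F_3|$, we get $|\nabla\Phi|^2\le\frac19\Phi_2\Phi_3+\rho$ and hence
$$
|\nabla\Phi|\le\tfrac16(\Phi_2+\Phi_3)+\sqrt\rho.
$$
Set $\eta=e^{2-n/26}$. Using $F_i\le1$ and integrating over $x$ first, we see from \eqref{tail} that $\int\rho\le\eta\|\nabla F_2\|_2\|\nabla F_3\|_2$. The first term of \eqref{derivative} is therefore at most
$$
\frac12\int(a_1a_2+a_1a_3)\ud\nu+3\sqrt\eta\,\|\nabla F_1\|_2\|\nabla F_2\|_2^{1/2}\|\nabla F_3\|_2^{1/2}.
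$$
As $a_1a_2+a_1a_3\le a_1^2+a_2^2+a_3^2$, we are left with
$$
I'(t)\le3\sqrt\eta\,\|\nabla F_1\|_2\|\nabla F_2\|_2^{1/2}\|\nabla F_3\|_2^{1/2}.
$$

From $\partial_t\|f_i\|_2^2=-2\|\nabla f_i\|_2^2$ and $|\nabla F_i|\le2|\nabla f_i|$, we have $\int_0^\infty\|\nabla F_i\|_2^2\ud t\le2$. H\"older's inequality finally gives
$$
I(0)\ge\prod_i\mu(A_i)^2-6\sqrt\eta\ge e^{-3n/200}-6e^{1-n/52},
$$
which is positive for $n\ge1000$.
\end{proof}

The exponent $\beta(n-1)$ will come from the sets that are unions of double cosets. We need three elementary estimates for them. Let $\sigma$ denote the uniform probability measure on a unit sphere. In the notation of Section~\ref{secdouble}, let $\Omega(g)$ be the product of the $j-1$ largest singular values of $Y(g)$.

\begin{lemma}
\label{sphere}
Let $q\ge2$ and $2\le j\le n/4$.
\begin{enumerate}
\item Let $M$ be a self-adjoint operator on $\F^q$ with eigenvalues $0\le s_1\le\cdots\le s_q$, where $s_2>0$. For $r>0$,
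$$
\sigma\{u:|Mu|\le r\}\le C^q\,r^{\beta(q-1)}(s_2\cdots s_q)^{-\beta}.
$$
\item If $\ell$ is a line in $\F^q$ and $0<r\le1$, then
$$
\sigma\{u:\dist(u,\ell)\le r\}\ge C^{-q}r^{\beta(q-1)}.
$$
\item If $v\in E$ is a unit vector and $g$ is Haar distributed in $G_n$, then
$$
\esp\left(\Omega(g)^{-2\beta}\mid gv\right)\le4^{\beta j}.
$$
\end{enumerate}
\end{lemma}
\begin{proof}
The measure of a subset of the sphere is the relative volume of the cone over it in the unit ball. Write points of $\F^q$ as $(x_1,x')\in\F\times\F^{q-1}$. The product of the unit balls of $\F$ and $\F^{q-1}$ has between $1$ and $2^{\beta q/2}$ times the volume of the unit ball of $\F^q$.
\begin{enumerate}
\item In an eigenbasis, the cone lies in the set where $|x_1|\le1$ and $\sum_{i\ge2}s_i^2|x_i|^2\le r^2$.

\item If $\ell$ is the first axis, the cone contains the set where $\frac13\le|x_1|\le\frac23$ and $|x'|\le r/3$.

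\item Complete $e_1=v$ to an orthonormal basis $e_1,\dots,e_j$ of $E$. By interlacing, $\Omega(g)$ is at least the product of the singular values of the restriction of $Y(g)$ to $\spn(e_2,\dots,e_j)$. Computing this product by Gram--Schmidt, we get
$$
\Omega(g)\ge\prod_{i=2}^j\tau_i,\qquad\tau_i=\dist\bigl(ge_i,\,E+\spn(ge_1,\dots,ge_{i-1})\bigr).
$$
Given $ge_1,\dots,ge_{i-1}$, the vector $ge_i$ is uniform on the sphere of their orthogonal complement. The number $\tau_i$ is the length of its projection on a subspace of that complement, of dimension at least $n-2j\ge n/2$. So $\tau_i^2$ is either $1$ or a Beta variable with parameters $a\ge\beta n/4$ and $b\le\beta n/2-a$. As $n\ge8$, the conditional expectation of $\tau_i^{-2\beta}$ in the latter case is
$$
\prod_{t=1}^\beta\frac{a+b-t}{a-t}\le4^\beta.
$$
We apply this for $i=j,j-1,\dots,2$ in turn.\qedhere
\end{enumerate}
\end{proof}

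\begin{prop}
\label{biinvariant}
Let $H=G_E$, where $E$ has dimension $2\le j\le n/4$. If $T\subset G_n$ is a compact set of positive measure with $HTH=T$, then $T^N=G_n$ for all $N\ge C\mu(T)^{-1/(\beta(n-1))}$.
\end{prop}
\begin{proof}
Suppose that $T^{6l}\ne G_n$, and set $\theta=\pi/2l$ and $r=\sin\theta$. We will show that
\begin{equation}
\label{target}
\mu(T)\le C^nr^{\beta(n-1)}.
\end{equation}
This gives $l\le C\mu(T)^{-1/(\beta(n-1))}$, and hence the proposition.

Choose $g_0\in T$ where $\Omega$ is largest, and write $\Omega_0=\Omega(g_0)$ and $X_0=X(g_0)$. Since $\Omega>0$ almost everywhere, $\Omega_0>0$. Consider the contractions
$$
M'=(I-X_0X_0^*)^{1/2}\ \text{ on }E,\qquad M=(I-X_0^*X_0)^{1/2}\oplus I\ \text{ on }E\oplus E^\perp.
$$
For each of them, the product of all the eigenvalues but the smallest is $\Omega_0$.

Let $g\in T$. By Lemma~\ref{double}(2) with $\Gamma=0$, the matrix $X_0X(g)X_0$ is the block of an element of $T^3$. By Lemma~\ref{double}(3), there is a unit vector $u\in E$ with $|X_0X(g)X_0u|>\cos\theta$. The unit vector $v_0=X_0u/|X_0u|$ then satisfies
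$$
|X_0^*v_0|\ge|X_0u|>\cos\theta,\qquad|X_0X(g)v_0|>\cos\theta.
$$
These inequalities say that $|M'v_0|<r$ and $|Mgv_0|<r$. Every unit vector $v\in E$ within distance $r$ of the line of $v_0$ thus satisfies
\begin{equation}
\label{constraints}
|M'v|\le2r\qquad\text{and}\qquad|Mgv|\le2r.
\end{equation}

We now integrate $\Omega(g)^{-2\beta}$ over all the pairs $(g,v)$ that satisfy \eqref{constraints}, with $g\in G_n$ and $v$ on the sphere of $E$. Keeping only $g\in T$ and using Lemma~\ref{sphere}(2), the integral is at least
$$
\mu(T)\,\Omega_0^{-2\beta}\,C^{-j}r^{\beta(j-1)}.
$$
On the other hand, for fixed $v$ the vector $gv$ is uniform on the sphere of $\F^n$. We condition on it and use Lemma~\ref{sphere}(3), then apply Lemma~\ref{sphere}(1) to $M$ and to $M'$. The integral is at most
$$
4^{\beta j}\cdot C^n(2r)^{\beta(n-1)}\Omega_0^{-\beta}\cdot C^j(2r)^{\beta(j-1)}\Omega_0^{-\beta}.
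$$
The factors $\Omega_0^{-2\beta}$ and $r^{\beta(j-1)}$ cancel when the two bounds are compared, and we obtain \eqref{target}.
\end{proof}

\subsection{Discussion of Theorem~\ref{inverse}}
\label{secinverse}
It remains to find a subgroup in a set about which we know only that it grows slowly. The group in the next statement need not be simple or connected.

\begin{thm}
\label{inverse}
Let $G$ be a compact Lie group, let $A,S\subset G$ be compact sets of positive measure and let $W=AS$. Suppose that the real numbers $p\ge4$ and $\Lambda>0$ satisfy
\begin{equation}
\label{hypothesis}
\frac{\mu(W)}{\mu(A)}\left(\frac{\mu(W)}{\mu(S)}\right)^{p/2}<e^{(p-2)\Lambda},
\end{equation}
and let $s=(p-1)^a$ for an integer $a\ge0$. Then $G$ has a closed subgroup $H$ with
$$
\codim H\le(p-1)\,s^2e^{2\Lambda/s}
$$
and with the following property. For every closed subgroup $H'\subset H$, the density of $W$ in $H'x$, averaged over $x\in W$, is at least $e^{-2\Lambda}$.
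\end{thm}

The case quoted in the introduction is $S=A$, $p=4$ and $\Lambda=2\log K$, with $s$ the power of $3$ in $[\Lambda,3\Lambda)$.

\begin{proof}
All functions are real. We write $v_b(x)=v(b^{-1}x)$ for $b\in G$. For a nonnegative unit vector $w\in L^2(G)$, define
$$
L_wv(g)=\langle v_g,w\rangle=\int v(x)w(gx)\ud x,\qquad m(w)=\sup_{\|v\|_2=1}\|L_wv\|_p^p.
$$
We have $\|L_wv\|_2\le\|w\|_1\|v\|_2$ by Young's inequality. The number $m(w)$ depends continuously on $w\in L^2(G)$, by Cauchy--Schwarz.

Take first $w_0=1_W/\sqrt{\mu(W)}$. If $v=1_S/\sqrt{\mu(S)}$, then $L_{w_0}v=\sqrt{\mu(S)/\mu(W)}$ on $A$. So $\|w_0\|_1^2/m(w_0)$ is at most the left-hand side of \eqref{hypothesis}. As that inequality is strict, we can find $\Lambda'<\Lambda$ and a smooth, strictly positive unit vector $w$ such that
\begin{equation}
\label{smooth}
\|w\|_1^2\le e^{(p-2)\Lambda'}m(w),\qquad\|w-w_0\|_2\le e^{-\Lambda'}-e^{-\Lambda}.
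\end{equation}
From now on, $L=L_w$ and $m=m(w)$.

\subsubsection*{The extremal function.} The operator $L$ is compact from $L^2$ to $L^p$, so the supremum $m$ is attained at a unit vector $v$. Replacing $v$ by $|v|$, we may assume $v\ge0$. Then $\varphi=Lv$ is smooth and strictly positive. The Euler--Lagrange equation is
\begin{equation}
\label{EL}
L^*(\varphi^{p-1})=mv,\qquad\text{where }L^*\psi(x)=\int\psi(g)w(gx)\ud g.
\end{equation}
It shows that $v$ is smooth and strictly positive too.

Since $Lv_b(g)=\varphi(gb)$, every translate $v_b$ is also extremal and satisfies the same equation. For $\xi$ in the Lie algebra of $G$, let $\xi v$ be the derivative of $v_{\exp t\xi}$ at $t=0$. Differentiating \eqref{EL} along these translates gives
\begin{equation}
\label{linearized}
(p-1)\,L^*\bigl(\varphi^{p-2}L(\xi v)\bigr)=m\,\xi v.
\end{equation}
Let $H_0=\{b:v_b=v\}$. Its Lie algebra is the kernel of $\xi\mapsto\xi v$. Its codimension is therefore the dimension $N$ of the space $\mathscr{U}$ of all the functions $U=\xi v/v$.

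\subsubsection*{Moments.} We introduce the probability measures $P=v^2\ud x$ and $Q=m^{-1}\varphi^p\ud g$, and the operators
$$
RF=\frac{L(Fv)}{\varphi},\qquad R^*\Psi=\frac{L^*(\Psi\varphi^{p-1})}{mv}.
$$
They satisfy $\int(RF)\Psi\ud Q=\int F(R^*\Psi)\ud P$. Both preserve positivity and fix the constants, the second one because of \eqref{EL}. The definition of $m$ says that $\|RF\|_{L^p(Q)}\le\|F\|_{L^2(P)}$. By duality, $\|R^*\Psi\|_{L^2(P)}\le\|\Psi\|_{L^{p/(p-1)}(Q)}$.

For $t\ge1$, apply these two inequalities to $|F|^t$ and $|\Psi|^{(p-1)t}$. Jensen's inequality then gives
$$
\|RF\|_{L^{pt}(Q)}\le\|F\|_{L^{2t}(P)},\qquad\|R^*\Psi\|_{L^{2(p-1)t}(P)}\le\|\Psi\|_{L^{pt}(Q)}.
$$
For $U\in\mathscr{U}$, equation \eqref{linearized} reads
\begin{equation}
\label{eigen}
R^*RU=\frac{U}{p-1}.
\end{equation}
Hence $\|U\|_{L^{2(p-1)t}(P)}\le(p-1)\|U\|_{L^{2t}(P)}$. Iterating this $a$ times from $t=1$, we get
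\begin{equation}
\label{growth}
\|U\|_{L^{2s}(P)}\le s\,\|U\|_{L^2(P)}.
\end{equation}

\subsubsection*{The codimension.} Fix $g\in G$. We have $RF(g)=\int F\kappa\ud P$ with
$$
\kappa(x)=\frac{w(gx)}{v(x)\varphi(g)},\qquad\|\kappa\|_{L^1(P)}=1,\qquad\|\kappa\|_{L^2(P)}=\frac1{\varphi(g)}.
$$
By interpolation, the norm of $\kappa$ in $L^{2s/(2s-1)}(P)$ is at most $\varphi(g)^{-1/s}$. Together with \eqref{growth}, this shows that the linear form $U\mapsto RU(g)$ has norm at most $s\varphi(g)^{-1/s}$ on $\mathscr{U}\subset L^2(P)$. If $U_1,\dots,U_N$ is an orthonormal basis of $\mathscr{U}$, then
$$
\sum_{i=1}^N\bigl(RU_i(g)\bigr)^2\le s^2\varphi(g)^{-2/s}.
$$
We integrate this against $Q$. By \eqref{eigen}, each term on the left contributes $1/(p-1)$. For the right-hand side, \eqref{smooth} gives
\begin{equation}
\label{negative}
\int\varphi^{-(p-2)}\ud Q=\frac{\|\varphi\|_2^2}{m}\le\frac{\|w\|_1^2}{m}\le e^{(p-2)\Lambda'}.
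\end{equation}
Since $2/s\le p-2$, it follows that $\int\varphi^{-2/s}\ud Q\le e^{2\Lambda/s}$, and so $N\le(p-1)s^2e^{2\Lambda/s}$.

\subsubsection*{The density.} By \eqref{negative}, there is $g$ with $\langle v_g,w\rangle=\varphi(g)\ge e^{-\Lambda'}$. By \eqref{smooth}, $\langle v_g,w_0\rangle\ge e^{-\Lambda}$. We take $H=gH_0g^{-1}$, the stabilizer of $v_g$. Let $H'\subset H$ be a closed subgroup, and let $\Pi$ be the orthogonal projection on the left $H'$-invariant functions. As $\Pi v_g=v_g$,
$$
e^{-2\Lambda}\le\|\Pi w_0\|_2^2=\langle\Pi w_0,w_0\rangle=\frac1{\mu(W)}\int_W\mu_{H'}(H'\cap Wx^{-1})\ud x.\qedhere
$$
\end{proof}

\subsection{Discussion of Theorem~\ref{diameter}}
The sets that matter for Theorem~\ref{diameter} have doubling $K=e^{O(n)}$, so $\log^2K$ is comparable to the dimension of $G_n$. We gain the small constant required by Lemma~\ref{subgroups} by using a large but bounded number of factors.

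\begin{prop}
\label{coset}
There are absolute constants $k_0$ and $n_0$ with the following property. Let $n\ge n_0$, and let $B\subset G_n$ be a compact set of positive measure with
$$
\mu(B^{k_0+1})\le(k_0+1)^{4n}\mu(B).
$$
Then $B^{3k_0+3}$ contains a coset $xG_E$ with $\dim E=\lfloor n/4\rfloor$.
\end{prop}
\begin{proof}
We write $k$ for $k_0$ in this proof. Let $\epsilon=8\log(k+1)/k$, and fix an integer $k\ge3$ so large that
$$
2\epsilon\le\frac1{800},\qquad e^2(k+1)^{3/2}\epsilon^2\le\frac1{300}.
$$
Set $D=4n\log(k+1)$ and $\Lambda=2D/k=\epsilon n$. By the pigeonhole principle, there is $1\le i\le k$ with $\mu(B^{i+1})\le e^{D/k}\mu(B^i)$. We use Theorem~\ref{inverse} with $A=B$, $S=B^i$ and $W=B^{i+1}$. We have $\mu(W)\le\mu(B^{k+1})\le e^D\mu(B)$, and
\begin{equation}
\label{check}
D+\frac{pD}{2k}<(p-2)\frac{2D}k\qquad\text{for all }p\ge k+2,
\end{equation}
so \eqref{hypothesis} holds for all those $p$.

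For large $n$, the largest integer $a$ with $(k+1)^a\le\Lambda$ is at least $2$. We choose $p-1=\Lambda^{1/a}$, which lies between $k+1$ and $(k+1)^{3/2}$. Then $s=\Lambda$, and the subgroup of Theorem~\ref{inverse} has codimension at most
$$
e^2(k+1)^{3/2}\Lambda^2\le n^2/300.
$$
By Lemma~\ref{subgroups} it contains some $H_1=G_F$ with $\dim F\le n/12$. Call a coset \emph{rich} if $W$ has density at least $e^{-n/800}$ in it. Theorem~\ref{inverse} provides a rich coset $H_1z=zH_2$, where $H_2=z^{-1}H_1z$.

The element $z$ need not normalize $H_1$, so we pass to smaller cosets that can be multiplied together. Let $K_0=H_1\cap H_2$. By averaging, $zH_2$ contains a rich coset $yK_0=(yK_0y^{-1})y$. This in turn contains a rich coset $Ky_2$, where
$$
K=yK_0y^{-1}\cap H_2.
$$
Since $y_2\in yK_0$, we have $y_2^{-1}Ky_2\subset K_0\subset H_1$. We also have $K\subset H_2$. Averaging twice more, we find rich cosets
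$$
y_1K\subset zH_2\qquad\text{and}\qquad(y_2^{-1}Ky_2)y_3\subset H_1z.
$$
There are thus sets $A_1,A_2,A_3\subset K$, each of measure at least $e^{-n/800}$ in $K$, such that $W$ contains $y_1A_1$, $A_2y_2$ and $y_2^{-1}A_3y_2y_3$.

The group $K$ is an intersection of three conjugates of $G_F$. It is therefore the pointwise stabilizer of a subspace of dimension at most $n/4$, and is isomorphic to $G_{n'}$ with $n'\ge3n/4$. For large $n$, Proposition~\ref{three} applies to $K$ and gives
$$
W^3\supset y_1A_1A_2A_3y_2y_3=y_1Ky_2y_3.
$$
This is a left coset of a conjugate of $K$, and $B^{3k+3}$ contains a translate of it. Enlarging the fixed subspace to dimension $\lfloor n/4\rfloor$ only makes the coset smaller.
\end{proof}

For the finitely many groups of small rank we use the following result.

\begin{thm}[Machado \cite{Ma}]
\label{machado}
Let $G$ be a nontrivial compact connected Lie group, and let $d$ be the least codimension of a proper closed subgroup. There is a constant $C_G$ such that every compact $A\subset G$ satisfies
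$$
\mu(A^2)\ge\left(2^d-C_G\,\mu(A)^{2/d}\right)\mu(A).
$$
\end{thm}

\begin{proof}[Proof of Theorem~\ref{diameter}]
After passing to a subset of at least half the measure, we may assume that $A$ is compact. It is enough to find one $k\le C\mu(A)^{-1/d}$ with $A^k=G$, since all the higher powers are then equal to $G$ as well.

Suppose first that $G=G_n$ with $n\ge\max(n_0,8)$, so that $d=\beta(n-1)\le4n$. The sequence $\mu(A^t)/t^d$ tends to $0$. Choose $t\ge1$ where it is largest, and let $B=A^t$. Then
$$
\mu(B)\ge t^d\mu(A),\qquad\mu(B^{k_0+1})\le(k_0+1)^d\mu(B).
$$
Set $k_1=3k_0+3$. By Proposition~\ref{coset}, $B^{k_1}$ contains a coset $xH$, where $H=G_E$ and $\dim E=\lfloor n/4\rfloor$.

The set $T=HBxH$ is compact and has measure at least $\mu(B)$. By Proposition~\ref{biinvariant}, $T^N=G$ for some $1\le N\le C\mu(B)^{-1/d}$. Hence
$$
G=xT^N=xH(BxH)^N\subset B^{k_1+N(k_1+1)}.
$$
The right-hand side is $A^k$ with
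$$
k\le(2k_1+1)Nt\le C\,t\,\mu(B)^{-1/d}\le C\mu(A)^{-1/d}.
$$

For $G=\Spin(n)$, we apply this to the image of $A$ in $\SO(n)$, which has measure at least $\mu(A)$. We get $\mu(A^k)\ge1/2$. By Kemperman's inequality the compact set $A^{2k}$ has full measure, so it equals $G$. For a quotient of $\SU(n)$, $\Sp(2n)$ or $\Spin(n)$ by a central subgroup, we apply the result to the preimage of $A$, which has the same measure. None of these operations changes $d$.

Only finitely many groups remain, so the constant may now depend on $G$. Let $\alpha_i=\mu(A^{2^i})^{1/d}$. By Theorem~\ref{machado}, there is $0<\alpha_*<1/4$, depending only on $G$, such that
$$
\alpha_{i+1}\ge2\alpha_ie^{-\alpha_i}\ge\tfrac32\alpha_i\qquad\text{whenever }\alpha_i\le\alpha_*.
$$
Let $J$ be the first index with $\alpha_J>\alpha_*$. Then $\sum_{i<J}\alpha_i\le3\alpha_*<1$, so $1\ge\alpha_J\ge2^J\alpha_0/e$. By Kemperman's inequality, $A^k=G$ for
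$$
k=2^J\lceil\alpha_*^{-d}\rceil\le e\,\lceil\alpha_*^{-d}\rceil\,\mu(A)^{-1/d}.\qedhere
$$
\end{proof}

\subsubsection*{Remarks.}
\begin{itemize}
\item Theorem~\ref{diameter} shows that a set of measure $e^{-Ln}$ in a classical group gives a diameter bounded in terms of $L$ alone. Proposition~\ref{three} gives this only for small $L$ and says nothing about the exponent $1/d$. That exponent comes entirely from Proposition~\ref{biinvariant}, whose bound does not deteriorate with $\dim E$. This is why the rough estimate $\dim E\le n/4$ was enough.

\item In Proposition~\ref{three} we only used the tail bound \eqref{tail}. A bound of this kind can also be derived from concentration of measure~\cite{GM}. The count of matchings gives explicit constants for the three families at once.

\item Theorem~\ref{inverse} can produce a full subgroup in any compact Lie group. Suppose that $A$ is compact and that $0<\mu(A^{k+1})\le e^{k/6}\mu(A)$ for some $k\ge3$. Use the pigeonhole step of Proposition~\ref{coset} and \eqref{check}, with $D=k/6$, $p=k+2$ and $s=1$. We obtain a closed subgroup $H$ of codimension at most $2(k+1)$, and a coset of $H$ in which $W$ has density at least $e^{-2/3}>1/2$. Hence $H\subset WW^{-1}\subset A^{k+1}A^{-(k+1)}$.

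\item We have not tried to compute the constant in Theorem~\ref{diameter}. Our argument loses an absolute factor in the number of products. It therefore does not determine the least value of $\mu(A^2)$ for a given $\mu(A)$.
\end{itemize}

\end{document}
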